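\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\pf}{\noindent{\tt Proof: }}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[theorem]
\newtheorem{proposition}{Proposition}[subsection]
\newcounter{rem}[section]
\newenvironment{remark}{\par\medskip\noindent\stepcounter{rem}{\tt Remark
\arabic{section}.\arabic{rem}:}}{\par\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Poincar\'e's non-integrability theorem\\ at a fixed value of the small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
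\maketitle

\begin{abstract}
The theorem of Poincar\'e excludes those first integrals of a nearly integrable
Hamiltonian which can be expanded in the small parameter. It gives no
information about any one value of this parameter. It is shown that no
assumption on the parameter dependence of the integral is needed. Consider a
real-analytic, Kolmogorov non-degenerate family with any number of degrees of
freedom, whose secular resonances have dense directions. Then for all small
values of the parameter outside a countable set, every $C^2$ first integral is
functionally dependent on the Hamiltonian along all the KAM tori. In particular,
there is no additional analytic integral. Neither convexity, nor genericity, nor
lower bounds on Fourier coefficients are required. The result applies to the
planar circular restricted three-body problem with a fixed mass ratio.
\end{abstract}

\tableofcontents

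\section{Introduction}
The general problem of dynamics, in the sense of Poincar\'e \cite{P}, is the
study of real-analytic Hamiltonians
\begin{equation}
H_\eps(p,q)=h(p)+\eps f(p,q)+O(\eps^2),\qquad (p,q)\in B\times\T^n,\quad
B\subset\R^n,\quad n\geq2,
\label{ham}
\end{equation}
where $h$ has a non-degenerate Hessian. A resonance $k\cdot\partial h(p)=0$ is
called secular if the harmonics of $f$ parallel to $k$ do not all vanish on it.
Poincar\'e proved that if there are sufficiently many secular resonances, then
every first integral of the form $F_0+\eps F_1+\ldots$ is functionally dependent
on $H_\eps$.

The limitation of this theorem is well known, see \cite{AKN,K}. A mechanical
system comes with one value of $\eps$. The theorem allows $H_\eps$ to be
integrable for every $\eps\neq0$, as long as the integrals behave badly when
$\eps\to0$. The reason lies in the order of the limits. First order perturbation
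theory shows that a secular resonance $k$ breaks up when $|\eps|<\eps(k)$, but
$\eps(k)$ may tend to zero as $|k|\to\infty$. For a given $\eps$ one then
controls finitely many resonances only, and an integrable system may well have
finitely many resonance zones. At the remaining resonances the first order term
can be arbitrarily small compared with those of higher order.

The extensions of the theorem by Fermi \cite{Fer} and Benettin et al
\cite{BFGG} also rely on an expansion in $\eps$. For recent criteria in the same
tradition see \cite{MY,GM,ZMEV}. Non-integrability of an individual Hamiltonian
has been obtained under hypotheses of a different nature. It holds generically
\cite{MM}. Meromorphic integrals can be excluded by the monodromy of a
particular complex solution \cite{Z,Y}. Real-analytic integrals can be excluded
by splitting of separatrices \cite{K}, which in the restricted three-body
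problem has been done using the orbits parabolic to infinity \cite{X,GMS}. As
for the separatrices born at a simple resonance of (\ref{ham}), their splitting
is exponentially small. Rudnev \cite{R} gave a general theory with upper bounds
for it in the convex case. To infer non-integrability one would need lower
bounds, which do not follow from Poincar\'e's condition in any known way.

\medskip\noindent
The aim of this paper is to prove Poincar\'e's theorem for a fixed $\eps$,
at the price of a countable set of exceptional values. On a KAM torus, the flow
of a first integral $F$ is a translation with some constant velocity $\nu$.
Theorem \ref{main} states that, for non-exceptional $\eps$, the vector $\nu$ is
orthogonal to every limit direction of secular vectors which is orthogonal to
the frequency of the torus. If there are enough such directions, then
$dF\wedge dH_\eps=0$ on all the KAM tori, that is on most of the phase space.
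The integral is only required to be $C^2$ near the torus. The secular harmonics
are only required to be non-zero: they may be arbitrarily small and arbitrarily
sparse.

The closest earlier results are two dichotomies for analytic families.
P\'erez-Marco \cite{PM} showed that convergence of Birkhoff normal forms and
integrals at an equilibrium holds either throughout a family or on a polar set
of parameters only. Arnaud, Massetti and Sorrentino \cite{AMS} showed that in a
family of positive twist maps, a Lagrangian torus filled with periodic orbits
exists either for all parameter values or for isolated ones. The present proof
shares with them the use of analytic continuation in the parameter. Periodic
Lagrangian tori are not available here, for if $n\geq3$ a single integral does
not produce them, and $h$ need not be convex.

Instead we use the object underlying \cite{R}: a simply resonant torus, viewed
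as a circle of $(n-1)$-tori labelled by the slow angle. The obstruction to
the survival of one of these is a finite set of modifying terms in the sense of
Moser \cite{Mo}, see also \cite{Fe}. Similar obstructions, depending on the slow
angle, appear in the work of Cheng \cite{Ch} and Corsi and Gentile \cite{CG}. The
modifying terms are holomorphic in $\eps$, and we show that they vanish {\em
exactly} whenever $H_\eps$ has an integral whose flow moves the slow angle. Thus
if such integrals exist for infinitely many $\eps$, with uniform bounds, the
torus survives for all $\eps$ in a complex disc. This makes it possible to
eliminate a whole cone of resonances from the Hamiltonian, scale after scale,
{\em without shrinking the disc}. Eventually one reaches a secular resonance and
a contradiction. That an integral forces resonant terms to be quadratically
small is an idea familiar from R\"ussmann \cite{Ru} and Ito \cite{I}. The new
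point is that this smallness is transferred to parameter values for which no
integral is given.

\medskip\noindent
The plan is as follows. Section 2 describes the model, and states Theorem
\ref{main} with its corollaries. Section 3 is self-contained and deals with one
simple resonance. Its result, Theorem \ref{kam}, is the propagation principle
just described. Section 4 contains the Iterative lemma eliminating the
resonances, the conclusion of the proof of Theorem \ref{main}, and the
application to the three-body problem. The linear equations and the Newton
scheme used in Section 3 are treated in the Appendices.

\section{Secular resonances and first integrals}
This section fixes the setting and recalls the one result which is used without
proof, the classical KAM theorem. The main theorem is then formulated.

\subsection{Preliminaries}
\renewcommand{\theenumi}{N.\arabic{enumi}}
{\bf Notation:}
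\begin{enumerate}
\item $\T^n=\R^n/2\pi\Z^n$. Vectors are measured in the Euclidean norm. The
Fourier coefficients of $u$ are $u_l$, and its mean over the periodic variables
is $\av u$.
\item The Poisson bracket is $\{u,v\}=u_p\cdot v_q-u_q\cdot v_p$. Thus $\{u,v\}$
is the derivative of $v$ along the Hamiltonian vector field $X_u$, whose flow is
denoted by $X^t_u$.
\item A holomorphic function or map is called {\em real} if it takes real values
when all its variables and parameters are real.
\item $C$ denotes a constant, usually an exponent, which depends on $n$ only and
may increase from line to line.
\end{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}

\noindent{\bf Model statement:} {\em The Hamiltonian (\ref{ham}) is
real-analytic in $(p,q,\eps)$ near $\overline B\times\T^n\times\{0\}$. The
frequency map $\partial h$ is a diffeomorphism near $\overline B$ and takes $B$
onto a bounded open ball $\Omega\subset\R^n$. Its inverse is denoted by
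$p(\omega)$.}

\medskip\noindent
Any point where the Hessian of $h$ is non-degenerate has arbitrarily small
neighborhoods $B$ of this kind.

\begin{definition}
A primitive vector $k\in\Z^n$ is {\em secular} if for some integer $j\neq0$ the
function $\omega\mapsto f_{jk}(p(\omega))$ takes a non-zero value on $\Omega\cap
k^\perp$. The closure in the unit sphere of the set of directions $k/|k|$ of
secular vectors is denoted by $\fD$.
\end{definition}

\subsection{First integrals on KAM tori}
For $\gamma>0$ consider the compact set of frequencies
\[
\Omega_\gamma=\{\omega\in\Omega:\ {\rm dist}(\omega,\partial\Omega)\geq\gamma,\ \
|l\cdot\omega|\geq\gamma|l|^{-n}\ \ \forall\, l\in\Z^n\setminus\{0\}\}.
\]
The following is the KAM theorem \cite{Ko,A}, with analytic dependence on $\eps$
\cite{Mo} and Lipschitz dependence on $\omega$ \cite{Po1,Po2}.

\begin{proposition}\label{classical}
There is $c_0>0$ with the following property. For small $\gamma$ and
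$\omega\in\Omega_\gamma$ there is a real holomorphic family of symplectic
embeddings $\Psi_{\omega,\eps}$, $|\eps|<c_0\gamma^2$, of a complex neighborhood
of $\{0\}\times\T^n$, such that $\Psi_{\omega,0}(p,q)=(p(\omega)+p,q)$ and
\begin{equation}
H_\eps\circ\Psi_{\omega,\eps}={\rm const}+\omega\cdot p+\tfrac12Q(q,\eps)p\cdot
p+O(p^3),\qquad\det\av Q\neq0.
\label{kolm}
\end{equation}
The maps $q\mapsto\Psi_{\omega,\eps}(0,q)$ depend continuously on
$\omega\in\Omega_\gamma$, uniformly in $(q,\eps)$. For real $\eps$ their images
lie in $B\times\T^n$ and fill it up to a set of measure $O(\gamma)$.
\end{proposition}
These images, for all admissible rational $\gamma$, will be called the {\em KAM
tori} of $H_\eps$. The complement of their union has measure $O(\sqrt{|\eps|})$.

\begin{lemma}\label{nu}
Let $F$ be a $C^2$ first integral of $H_\eps$, defined near a KAM torus. In the
coordinates (\ref{kolm}) one has $F_q=0$ and $F_p=\nu$ at $p=0$, for a constant
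vector $\nu\in\R^n$. In the original coordinates
\begin{equation}
\nu=\av{F_p\circ\Psi_{\omega,\eps}(0,\cdot)}.
\label{mean}
\end{equation}
\end{lemma}
\pf At $p=0$ the identity $\{H_\eps,F\}=0$ reads $\omega\cdot F_q=0$. So $F$ is
constant on the torus, and $F_q=0$ there. The $p$-derivative of the same
identity is $(\omega\cdot\partial_q)F_p+QF_q=0$, so $F_p$ is constant as well.
Thus $X_F$ is tangent to the torus, where it is given by $\dot q=\nu$. The
angular component of $\Psi_{\omega,\eps}(0,q)$ is $q$ plus a periodic function,
which gives (\ref{mean}). $\Box$

\medskip\noindent
Let us call $\nu$ the {\em translation vector} of $F$ on the torus. The
translation vector of $H_\eps$ is $\omega$. The differentials of several
integrals are linearly dependent on the torus exactly when their translation
vectors are.

\subsection{Main theorem}
\begin{theorem}\label{main}
Let the Hamiltonian (\ref{ham}) satisfy the Model statement. There exists an at
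most countable set ${\cal E}\subset\R$ such that the following holds for
$\eps\notin{\cal E}$. Take any KAM torus of $H_\eps$, with frequency $\omega$,
and any $C^2$ first integral of $H_\eps$ defined near this torus, with
translation vector $\nu$. Then
\[
e\cdot\nu=0\qquad\mbox{for all}\quad e\in\fD\cap\omega^\perp.
\]
\end{theorem}

\subsubsection*{Corollaries and remarks}
In the corollaries $\eps$ is real, sufficiently small and not in ${\cal E}$.

\begin{corollary}[No additional integral]\label{single}
Suppose $\fD\cap\omega^\perp$ spans $\omega^\perp$ for every non-resonant
$\omega\in\Omega$. Then every $C^2$ first integral $F$ of $H_\eps$ satisfies
$dF\wedge dH_\eps=0$ on each KAM torus in its domain. If $F$ is real-analytic on
$B\times\T^n$, then $dF\wedge dH_\eps\equiv0$.
\end{corollary}
Indeed, $\nu$ is then parallel to $\omega$, and the KAM tori form a set of
positive measure. The hypothesis holds in Poincar\'e's general case, when all
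but finitely many resonances meeting $\Omega$ are secular. For $n=2$ it amounts
to his condition that the secular resonances be dense.

\begin{corollary}[No complete integrability]\label{complete}
Suppose the union of the hyperplanes $k^\perp$ over the secular vectors $k$ is
dense in $\Omega$. Then any $n$ first integrals of $H_\eps$ of class $C^2$ have
linearly dependent differentials on each KAM torus in their domain.
\end{corollary}
Indeed, by compactness of the sphere $\fD\cap\omega^\perp$ is non-empty for each
$\omega\in\Omega$. So all the translation vectors lie in one hyperplane.

\begin{corollary}[Restricted three-body problem]\label{tbp}
Consider the planar circular restricted three-body problem, with primaries of
masses $1-\eps$ and $\eps$ at unit distance. Take an unperturbed Kepler torus
with semi-major axis $a>1/2$ and eccentricity in $(0,|1-1/a|)$, and any connected
open neighborhood of it. For all sufficiently small $\eps$ outside a countable
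set, every real-analytic first integral in this neighborhood is functionally
dependent on the Jacobi integral. Every $C^2$ first integral is so on a set of
positive measure.
\end{corollary}
This is proved at the end of Section 4.

\begin{remark}
If $H_\eps=\frac12|p|^2+\eps V(q)$, changing $\eps>0$ is equivalent to rescaling
$p$. An integral of $H_1$ defined for all high energies therefore gives an
integral of $H_\eps$ for every small $\eps>0$, and the exceptional set plays no
role. Hence if the directions of the non-zero harmonics of $V$ are dense, $H_1$
has no $C^2$ integral which is independent of it almost everywhere. An example
is $V=\prod_i(2-\cos q_i)^{-1}$.
\end{remark}

\begin{remark}
Exceptional values do occur: replacing $\eps f$ by $\eps(1-\eps/\eps_1)f$ does
not change $\fD$ and creates one at $\eps=\eps_1$. Whether ${\cal E}$ can
accumulate at zero under the hypothesis of Corollary \ref{single} is not settled
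here. Note also that there are $n$ smooth independent functions which are
conserved {\em on} the KAM tori \cite{Po1}. By Corollary \ref{complete} they
cannot be made into first integrals, with the same differentials, near any one
of the tori.
\end{remark}

\section{KAM theory at a simple resonance with an integral}
The notation in this section is independent of the preceding one. Let $d=n-1$.
The coordinates are $q=(z,y)$, where $y\in\T^d$ are the fast angles and $z$ is
the deviation of the slow angle from a chosen value. The conjugate momenta are
$p=(\xi,I)$, and $e_1$ is the first coordinate vector. No periodicity in $z$ is
assumed, so means are taken over $y$ only. Let
\[
D(r)=\{\max_i|p_i|<r,\ |z|<r,\ |\Im y|<r\},
\]
with the supremum norm $|\cdot|_r$. All the losses are measured by a single
large parameter $\Lambda\geq2$. The fast frequency $\varpi\in\R^d$ satisfies
\begin{equation}
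|l\cdot\varpi|\geq\Lambda^{-1}|l|^{-n},\qquad l\in\Z^d\setminus\{0\},
\label{dio}
\end{equation}
and we write $D_\varpi=\varpi\cdot\partial_y$.

\subsection{Set-up and statements}
Let $\Delta\subset\C$ be an open disc centered at zero. Let $E\subset\Delta\cap\R$
be a set with an accumulation point in $\Delta$. Consider a real holomorphic
Hamiltonian $H=N(p,\eps)+P(p,q,\eps)$ on $D(1/\Lambda)\times\Delta$ such that,
with $Q(\eps)=N_{pp}(0,\eps)$,
\begin{equation}
N_p(0,\eps)=(0,\varpi),\qquad|N|\leq\Lambda,\qquad|Q^{-1}|\leq\Lambda,\qquad|P|\leq\mu.
\label{setup}
\end{equation}

\begin{theorem}[Propagation of persistence]\label{kam}
Suppose that for each $\eps\in E$ the Hamiltonian $H$ has a first integral
$F_\eps$ on the real part of $D(1/\Lambda)$, with
\[
|F_\eps|_{C^2}\leq\Lambda,\qquad|\partial_\xi F_\eps|\geq\Lambda^{-1}.
\]
If $\mu\leq\Lambda^{-C}$, then for {\em every} $\eps\in\Delta$ there is an
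analytic map $K:\T^d\to D(1/\Lambda)$ with $D_\varpi K=X_H\circ K$, which is
within $\Lambda^C\mu$ of the torus $y\mapsto(p=0,\,z=0,\,y)$. Consequently
\begin{equation}
\big|\av{P_z|_{p=0,z=0}}\big|\leq\Lambda^C\mu^2,\qquad\eps\in\Delta.
\label{quad}
\end{equation}
\end{theorem}
No relation between the integrals $F_\eps$ for different $\eps$ is assumed.

The proof rests on a version of Moser's modifying terms theorem. Expand a
function in a Taylor series in $(z,p)$, with coefficients depending on $y$. Let
$T$ be the projection which keeps the monomials
\[
1,\quad z,\quad z^2,\quad p_i,\quad zp_i.
\]
\begin{definition}
The class $\fN$ of normal forms consists of the functions $N$ with
$TN=\varpi\cdot I$. The space $\fM$ of modifying terms consists of the
$y$-independent polynomials $\Phi=T\Phi$.
\end{definition}
Thus a normal form has the shape
\begin{equation}
\varpi\cdot I+\tfrac12{\sf Q}(y)p\cdot p+O\big((|z|+|p|)^3\big).
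\label{nf}
\end{equation}
It leaves the torus $\{p=0,z=0\}$ invariant, with frequency $\varpi$ and zero
Floquet exponents.

\begin{lemma}[Modifying terms lemma]\label{mod}
Let $N\in\fN$, $|N|_{1/\Lambda}\leq\Lambda$ and
$|P|_{1/\Lambda}\leq\mu\leq\Lambda^{-C}$. There exist $\Phi\in\fM$ and a
symplectic map $G:D(1/2\Lambda)\to D(1/\Lambda)$ such that
\[
(N+P-\Phi)\circ G={\sf N}\in\fN,\qquad|\Phi|+|G-{\tt id}|+|{\sf
N}-N|\leq\Lambda^C\mu\quad\mbox{on }D(1/2\Lambda).
\]
If $N,P$ are real and depend holomorphically on parameters, so do $\Phi,G$.
\end{lemma}
The proof is given in the Appendices.

\subsection{Proof of Theorem \ref{kam}}
\subsubsection*{Holomorphic obstruction}
One can assume $N(0,\eps)=0$. For $c\in\C^n$ and $s\in\C$, both of size at most
$\Lambda^{-C}$, consider the symplectic map
\[
S(p,q)=(p+c+sze_1,\,q).
\]
Then $T(N\circ S)=\varpi\cdot I+\Phi^0$, with $\Phi^0\in\fM$. The coefficient of
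$p$ in $\Phi^0$ is $N_p(c)-N_p(0)$, and that of $zp$ is $sN_{pp}(c)e_1$. Apply
Lemma \ref{mod} to $N\circ S-\Phi^0\in\fN$ and $P\circ S$, with $\Lambda$
replaced by a power thereof. This gives
\begin{equation}
(H\circ S-\Phi)\circ G={\sf N}\in\fN,\qquad
\Phi=a+gz+\tfrac12mz^2+(b_0+zb)\cdot p,
\label{conj}
\end{equation}
where $\Phi-\Phi^0=O(\Lambda^C\mu)$, and everything is holomorphic in
$(c,s,\eps)$. In particular
\[
\big(Q^{-1}b_0,\ e_1\cdot Q^{-1}b\big)=(c,s)+O\big(\Lambda^C(|c|^2+|s|^2+\mu)\big).
\]
By the Cauchy inequality, the error term is a contraction of a ball of radius
$\Lambda^{-C}$ in $(c,s)$. Hence there are real holomorphic functions
$c(\eps),s(\eps)=O(\Lambda^C\mu)$ on the whole of $\Delta$, for which
\begin{equation}
b_0=0,\qquad e_1\cdot Q^{-1}b=0.
\label{norm}
\end{equation}
From now on $(c,s)$ are so chosen. The remaining coefficients form a holomorphic
vector function
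\[
\lambda(\eps)=(g,m,b),\qquad\eps\in\Delta.
\]

\subsubsection*{An integral annihilates the obstruction}
Fix $\eps\in E$. Let us show that $\lambda(\eps)=0$. Write $\eta$ for any quantity
of the form $\Lambda^C\mu$, and put
\[
F=F_\eps\circ S\circ G,\qquad\phi=\Phi\circ G.
\]
All the functions below are evaluated on the real torus $\{p=0,z=0\}$. There the
derivatives of $F$ up to the second order are bounded by $\Lambda^C$, and those
of $\phi-\Phi$ by $\eta|\lambda|$. Let
\[
v=\av{F_\xi},\qquad t=\av{F_z}.
\]
As $\partial_\xi F_\eps$ has constant sign, $|v|\geq1/2\Lambda$.

By (\ref{conj}) one has $\{{\sf N}+\phi,F\}=0$. This is an identity between $C^1$
functions, so it can be differentiated once. In view of (\ref{nf}) one gets
\begin{equation}
\begin{array}{rcl}
D_\varpi F+\{\phi,F\}&=&0,\\[1mm]
D_\varpi F_q+\partial_q\{\phi,F\}&=&0,\\[1mm]
D_\varpi F_p+{\sf Q}F_q+\partial_p\{\phi,F\}&=&0.
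\end{array}
\label{three}
\end{equation}
Up to errors $O(\eta|\lambda|)$ one may replace $\phi$ by $\Phi$ here, and
\[
\begin{array}{rcl}
\{\Phi,F\}&=&-gF_\xi,\\[1mm]
\partial_z\{\Phi,F\}&=&b\cdot F_q-mF_\xi-gF_{\xi z},\\[1mm]
\partial_p\{\Phi,F\}&=&-bF_\xi-gF_{\xi p}.
\end{array}
\]
We now take the means of (\ref{three}). The first equation gives
\begin{equation}
|g|\leq\eta|\lambda|.
\label{g}
\end{equation}
The second one shows that $|D_\varpi F_q|\leq\Lambda^C|\lambda|$. The matrix
${\sf Q}(y)$ is $\eta$-close to the constant matrix $Q$ in a complex strip of
width $\Lambda^{-C}$. By (\ref{dio}) one can write ${\sf Q}=\av{\sf Q}+D_\varpi
W$ with $|W|\leq\eta$. Since $\av{F_q}=te_1$, integration by parts yields
\[
\av{{\sf Q}F_q}=t\av{\sf Q}e_1-\av{WD_\varpi F_q}=t\av{\sf Q}e_1+O(\eta|\lambda|).
\]
Therefore the third equation, together with (\ref{g}), gives
\begin{equation}
t\av{\sf Q}e_1-vb=O(\eta|\lambda|).
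\label{tb}
\end{equation}
Apply the functional $e_1\cdot Q^{-1}$ to (\ref{tb}). It kills $b$ by
(\ref{norm}), and takes the value $1+O(\eta)$ on $\av{\sf Q}e_1$. So
$|t|\leq\eta|\lambda|$, and then (\ref{tb}) gives $|b|\leq\eta|\lambda|$. Finally,
the mean of the $z$-component of the second equation is
\[
(b\cdot e_1)t-mv=O(\eta|\lambda|),
\]
whence $|m|\leq\eta|\lambda|$. Altogether $|\lambda|\leq\Lambda^C\mu|\lambda|$,
and so $\lambda(\eps)=0$.

\subsubsection*{Continuation in the parameter}
As $E$ has an accumulation point in $\Delta$, the function $\lambda$ vanishes
identically. So for all $\eps\in\Delta$ one has $H\circ S\circ G={\sf N}+a$, and
the restriction $K$ of $S\circ G$ to $\{p=0,z=0\}$ is the required torus. The
$\xi$-component of the equation $D_\varpi K=X_H\circ K$ shows that $\av{P_z\circ
K}=0$. The second derivatives of $P$ near the torus are $O(\Lambda^C\mu)$, and
(\ref{quad}) follows. $\Box$

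\section{Elimination of a cone of resonances}
We return to the Hamiltonian (\ref{ham}). Throughout Sections 4.1 and 4.2, the
disc $\Delta$ and the set $E$ are as in Section 3, and for each $\eps\in E$ a
first integral $F_\eps$ of $H_\eps$ is given. We also fix a closed symmetric cone
${\cal C}\subset\R^n$ and a frequency $\omega\in\Omega$. The latter is required
to be Diophantine {\em outside} the cone only:
\begin{equation}
|l\cdot\omega|\geq\Lambda^{-1}|l|^{-n},\qquad l\in\Z^n\setminus{\cal C}.
\label{out}
\end{equation}
This condition persists when $\Lambda$ increases. Inside the cone the divisors
$l\cdot\omega$ are arbitrary, and may vanish.

\subsection{Set-up and statement of Iterative lemma}
Let $A=2n+3$, and let $L=L(n)$ be a large integer, to be fixed below. Put
\[
U_\Lambda=\{|p|<\Lambda^{-A},\ |\Im q|<\Lambda^{-1}\},\qquad\mu=\Lambda^{-L}.
\]

\begin{definition}\label{level}
A {\em normal form of level $\Lambda$ with constant $M\geq1$} is a real
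holomorphic family of symplectic maps $\Theta_\eps$, $\eps\in\Delta$, defined on
$U_\Lambda$, together with a real holomorphic decomposition
$H_\eps\circ\Theta_\eps=N(p,\eps)+P(p,q,\eps)$, such that:
\begin{enumerate}
\item $\Theta_0(p,q)=(p(\omega)+p,q)$, and $P=0$ at $\eps=0$;
\item $N_p(0,\eps)=\omega$, while $N_{pp}$, $N_{pp}^{-1}$ and $N_{ppp}$ are
bounded by $M$;
\item for $\eps\in E$, the function $F=F_\eps\circ\Theta_\eps$ is defined on the
real part of $U_\Lambda$, where $|F|_{C^2}\leq M$ and $|l\cdot F_p|\geq|l|/M$ for
all $l\in{\cal C}$;
\item $|P|\leq\mu$.
\end{enumerate}
\end{definition}

\begin{lemma}[Iterative lemma]\label{iter}
For every $M_0$ there exist $\kappa\geq2$ and $\Lambda_*$, depending only on
$M_0$, $n$ and $\Omega$, with the following property. Let $\Lambda\geq\Lambda_*$
and assume (\ref{out}). If there is a normal form of level $\Lambda$ with
constant $M\leq M_0$, then there is one of level $\kappa\Lambda$ with constant
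$M+\Lambda^{-1}$, for the same $\Delta$ and $E$.
\end{lemma}

\subsection{Proof of Iterative lemma}
Factors depending on $M_0$ and $\Omega$ are absorbed into powers of $\Lambda$, so
all the exponents depend on $n$ only. By (ii), for each $\eps$ the frequency
$w=N_p(p,\eps)$ can be used as a coordinate in place of $p$, on the complex ball
\[
|w-\omega|<R,\qquad R=\Lambda^{-A}/2M.
\]
The Fourier coefficients of $P$ become functions $P_l(w,\eps)$, with
\begin{equation}
|P_l|\leq\mu e^{-|l|/\Lambda}.
\label{four}
\end{equation}
Let $\pi_l$ be the orthogonal projection onto $l^\perp$, extended to $\C^n$ by
linearity. Call $l\in\Z^n$ {\em near} if $0<|l|\leq\Lambda^2$ and
$|\omega-\pi_l\omega|\leq R/8$. By (\ref{out}) and the choice of $A$, all the near
vectors belong to ${\cal C}$.

\subsubsection*{Resonant harmonics}
\begin{lemma}\label{res}
Let $\alpha=4(n+2)$. If $L(n)$ is large enough, then for every near $l$
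\[
|P_l(\pi_lw,\eps)|\leq\mu\Lambda^{-\alpha/2},\qquad|w-\omega|<R/16,\quad\eps\in\Delta.
\]
\end{lemma}
\pf Write $l=jk$ with $k$ primitive. Choose a unimodular matrix $U$ with first
row $k$ and entries bounded by $C|k|$. Then $|U|,|U^{-1}|\leq\Lambda^C$.

Let $w$ be a {\em real} point of $k^\perp$ with $|w-\pi_k\omega|\leq R/4$. Then
$Uw=(0,\varpi_0)$. For any $\sigma>0$, the ball of radius $C\sigma$ about
$\varpi_0$ contains a vector $\varpi$ with $|l'\cdot\varpi|\geq\sigma|l'|^{-n}$
for all $l'\in\Z^d\setminus\{0\}$. Indeed, the excluded slabs have total width
$2\sigma\sum|l'|^{-n-1}$. Let $\tilde w=U^{-1}(0,\varpi)\in k^\perp$. Taking
$\sigma=\Lambda^{-C_1}$, with $C_1=C_1(n)$ large, one gets from the Cauchy
inequality
\begin{equation}
|\tilde w-\omega|<R/2,\qquad|P_l(w,\eps)-P_l(\tilde
w,\eps)|\leq\tfrac12\mu\Lambda^{-\alpha}.
\label{lip}
\end{equation}

Let $\tilde p(\eps)$ be the point where $N_p=\tilde w$, and let $\beta\in\R$.
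Introduce symplectic coordinates $(\xi,I,z,y)$ by
\[
p=\tilde p(\eps)+U^{\sf T}(\xi,I),\qquad Uq=(\beta+z,y).
\]
Here $\partial_\xi=k\cdot\partial_p$, and $k\in{\cal C}$. So (ii)--(iv) imply the
hypotheses of Theorem \ref{kam}, after subtracting a constant from $N$, with
$\Lambda$ replaced by $\Lambda^{C_2}$. The exponent $C_2$ depends on $n$ but not
on $L$. If $L$ is large, the theorem applies, and (\ref{quad}) reads
\[
\Big|\sum_{j'\in\Z}j'P_{j'k}(\tilde w,\eps)e^{ij'\beta}\Big|\leq\Lambda^C\mu^2,
\qquad\beta\in\R,\quad\eps\in\Delta.
\]
Hence $|P_l(\tilde w,\eps)|\leq\Lambda^C\mu^2\leq\frac12\mu\Lambda^{-\alpha}$ for
$L$ large. By (\ref{lip}), $|P_l|\leq\mu\Lambda^{-\alpha}$ on the whole real ball
of radius $R/4$ about $\pi_k\omega$ in $k^\perp$.

It remains to pass to complex points. If $|w-\omega|<R/16$, write
$\pi_lw=w_1+iw_2$ with $w_1,w_2$ real, and suppose $w_2\neq0$. Consider the
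function $\zeta\mapsto P_l(w_1+\zeta w_2/|w_2|,\eps)$ on the half-disc
$|\zeta|<3R/16$, $\Im\zeta>0$. It is bounded by $\mu$, and by
$\mu\Lambda^{-\alpha}$ on the diameter. At the point $\zeta=i|w_2|$ the harmonic
measure of the diameter is at least $1-\frac4\pi\arctan\frac13>\frac12$. The
claim follows from the two-constants theorem. $\Box$

\subsubsection*{Homological equation}
Let $\kappa=8M_0^2$, and work in the domain
\[
U'=\{|p|<2(\kappa\Lambda)^{-A},\ |\Im q|<1/4\Lambda\},
\]
on which $|w-\omega|<R/16$. Put $Z_l(w)=P_l(\pi_lw)$ if $l$ is near, and $Z_l=0$
otherwise. Define
\[
\chi=\sum_{0<|l|\leq\Lambda^2}\frac{P_l(w)-Z_l(w)}{i\,l\cdot w}\,e^{il\cdot q},\qquad
w=N_p(p,\eps).
\]
If $l$ is not near, the denominator is at least $R/16$ in absolute value. If $l$
is near, the numerator vanishes together with the denominator, and the quotient
is a holomorphic function bounded by the gradient of $P_l$. Thus $\chi$ is real
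and holomorphic on $U'\times\Delta$, vanishes at $\eps=0$, and
$|\chi|\leq\Lambda^C\mu$ by (\ref{four}).

\subsubsection*{Analysis of transformed Hamiltonian}
Since $\{\chi,N\}=-w\cdot\chi_q$, on a slightly smaller domain one has
$(N+P)\circ X^1_\chi=N+P_0+P'$, where
\[
P'=\sum_{l\ {\rm near}}Z_le^{il\cdot q}+\sum_{|l|>\Lambda^2}P_le^{il\cdot q}
+\int_0^1\{\chi,P+(1-t)\{\chi,N\}\}\circ X^t_\chi\,dt.
\]
Taking the geometric mean of (\ref{four}) and the bound of Lemma \ref{res}, one
gets $|Z_l|\leq\mu\Lambda^{-\alpha/4}e^{-|l|/2\Lambda}$. So the three terms above
are bounded respectively by
\[
C\mu\Lambda^{n-\alpha/4}=C\mu\Lambda^{-2},\qquad
C\mu\Lambda^ne^{-\Lambda/2},\qquad\Lambda^C\mu^2.
\]
We now fix $L(n)$ large, and then $\Lambda_*\geq\kappa^L$ large. It follows that
$|P'|\leq\mu/\Lambda\leq(\kappa\Lambda)^{-L}$.

The function $N+P_0$ has gradient $\omega$ at a point $p'(\eps)=O(\Lambda^C\mu)$.
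This point is real holomorphic in $\eps$, and $p'(0)=0$. Compose
$\Theta_\eps\circ X^1_\chi$ with the translation by $p'(\eps)$, and restrict the
result to $U_{\kappa\Lambda}$. Properties (i), (iv) and the first part of (ii)
hold. The change of coordinates is $\Lambda^C\mu$-close to the identity in $C^2$,
and $P_0$ is $O(\Lambda^C\mu)$ in $C^3$. Hence the bounds in (ii) and (iii) hold
with the constant $M+\Lambda^{-1}$. $\Box$

\subsection{Conclusion of the proof of Theorem \ref{main}}
\subsubsection*{Uniform bounds}
For an admissible rational $\gamma$ and an integer $j\geq2$, let ${\cal
E}_{\gamma,j}$ be the set of real $\eps$ with $|\eps|\leq(1-1/j)c_0\gamma^2$ for
which there exist:
\begin{itemize}
\item a frequency $\omega_\eps\in\Omega_\gamma$ and a vector
$e_\eps\in\fD\cap\omega_\eps^\perp$;
\item a first integral $F_\eps$ of $H_\eps$ on the $1/j$-neighborhood of the
corresponding KAM torus, with $|F_\eps|_{C^2}\leq j$, whose translation vector
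$\nu$ satisfies $|e_\eps\cdot\nu|\geq1/j$.
\end{itemize}
Every $\eps$ for which the conclusion of the theorem fails belongs to one of
these sets. It suffices to prove that each of them is finite.

Suppose ${\cal E}_{\gamma,j}$ is infinite. Take a sequence of its distinct points
along which $\omega_\eps\to\omega_0\in\Omega_\gamma$ and $e_\eps\to
e\in\fD\cap\omega_0^\perp$. Use the continuity of the tori in $\omega$ and formula
(\ref{mean}). After finitely many terms are dropped, $F_\eps$ is defined on the
$1/2j$-neighborhood of the KAM torus with frequency $\omega_0$, and its
translation vector $\nu_\eps$ on {\em that} torus satisfies
\[
|e\cdot\nu_\eps|\geq1/2j.
\]
Let $E$ be the set of the remaining terms. Let $\Delta$ be a disc whose radius
lies strictly between $(1-1/j)c_0\gamma^2$ and $c_0\gamma^2$. The vectors
$\nu_\eps$ are bounded, so there is a closed symmetric circular cone ${\cal C}$,
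with axis $e$ and positive aperture, such that
\begin{equation}
|l\cdot\nu_\eps|\geq|l|/4j,\qquad l\in{\cal C},\quad\eps\in E.
\label{cone}
\end{equation}

\subsubsection*{Initial normal form}
Start from (\ref{kolm}) for the frequency $\omega_0$. Remove the angular
dependence of the terms of degrees $2,\ldots,2L$ in $p$ by the usual Birkhoff
steps. Each step is the time-one map of a zero-mean homogeneous polynomial in
$p$, obtained by inverting $\omega_0\cdot\partial_q$. It is real holomorphic in
$\eps$ near $\overline\Delta$, and is the identity at $\eps=0$. In a fixed complex
neighborhood of $\{p=0\}$ one arrives at
\[
N(p,\eps)+P(p,q,\eps),\qquad\av P=0,\quad P=O(|p|^{2L+1}),
\]
with $N_p(0,\eps)=\omega_0$ and $N_{pp}(0,\eps)$ uniformly invertible. These steps
fix the torus $\{p=0\}$ pointwise and change $p$ by $O(p^2)$. So by Lemma
\ref{nu} the transformed integrals satisfy $\partial_pF_\eps=\nu_\eps+O(|p|)$, and
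they are bounded in $C^2$, uniformly in $\eps\in E$.

Let $\delta>0$ be small. In what follows the $O$-symbols are uniform in $\delta$.
Since $e\in\fD$, there is a secular vector $k$ with $|k/|k|-e|<\delta$. Nothing is
assumed about its length. As $e\cdot\omega_0=0$, the set $\Omega\cap k^\perp$
contains a $d$-dimensional ball $\beta_\delta$ of radius $\delta$, at a distance
$O(\delta)$ from $\omega_0$. For $l\notin{\cal C}$, the projection of $l$ on
$k^\perp$ has length comparable to $|l|$. So the set of
$\omega\in\beta_\delta$ which violate
\[
|l\cdot\omega|\geq\delta^2|l|^{-n},\qquad l\in\Z^n\setminus{\cal C},
\]
has relative measure $O(\delta\sum|l|^{-n-1})=O(\delta)$. On the other hand, for
some $j_0\neq0$ the analytic function $f_{j_0k}(p(\omega))$ is not identically
zero on the connected set $\Omega\cap k^\perp$, so its zeros have measure zero.
Thus one can choose $\omega\in\beta_\delta$ satisfying (\ref{out}) with
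$\Lambda=\Lambda_0=\delta^{-2}$, and such that
\begin{equation}
k\cdot\omega=0,\qquad f_{j_0k}(p(\omega))\neq0.
\label{sec}
\end{equation}

Move the origin of the actions to the point where $N_p=\omega$. This is a real
holomorphic translation of size $O(\delta)$. On $U_{\Lambda_0}$ one has
$|P|=O(\delta^{2L+1})\leq\Lambda_0^{-L}$. In view of (\ref{cone}), we have obtained
a normal form of level $\Lambda_0$, with a constant $M$ independent of $\delta$.

\subsubsection*{Contradiction}
Let $M_0=M+1$, and take $\delta$ so small that $\Lambda_0\geq\max(\Lambda_*,2)$.
The increments of the constant in Lemma \ref{iter} add up to at most
$2/\Lambda_0\leq1$, so the lemma can be applied indefinitely. Hence there are
normal forms of arbitrarily high level $\Lambda$, all on the same disc $\Delta$.

Take one of them. Differentiate the identity $H_\eps\circ\Theta_\eps=N+P$ in
$\eps$ at $\eps=0$, $p=0$. By (i),
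\[
f(p(\omega),q)+\omega\cdot Y(q)={\rm const}+\partial_\eps P(0,q,0),
\]
where $Y$ is the action component of $\partial_\eps\Theta_\eps(0,q)$ at $\eps=0$.
As the maps $\Theta_\eps$ are symplectic, the one-form $Y\cdot dq$ is closed. So
the Fourier coefficient $Y_{j_0k}$ is parallel to $k$, and $\omega\cdot
Y_{j_0k}=0$. The Cauchy inequality in $\Delta$ now gives
\[
f_{j_0k}(p(\omega))=\partial_\eps P_{j_0k}\big|_{p=0,\,\eps=0}=O(\Lambda^{-L}).
\]
Letting $\Lambda\to\infty$ contradicts (\ref{sec}). This completes the proof of
Theorem \ref{main}. $\Box$

\subsubsection*{Application to the three-body problem}
Let us prove Corollary \ref{tbp}. Use the rotating frame centered at the heavy
primary, with the light one at $J=(1,0)$. If $x\in\R^2$ is the position and $u$
the momentum, the Hamiltonian, which is the Jacobi integral, equals $h+\eps f$
with
\[
h=\tfrac12|u|^2-\frac1{|x|}-(x_1u_2-x_2u_1),\qquad
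f=\frac1{|x|}-\frac1{|x-J|}+x\cdot J.
\]
In the Delaunay variables $h=-1/(2p_1^2)-p_2$. The semi-major axis is $a=p_1^2$,
and the eccentricity is $(1-p_2^2/p_1^2)^{1/2}$. The restriction on the
eccentricity means that the ellipse does not meet the unit circle, so $f$ is
analytic near the torus in question.

The Hessian of $h$ is degenerate. Following Poincar\'e, replace the Hamiltonian
by a function of it, say $\exp(h+\eps f)$, which has the same first integrals.
The Hessian of $e^h$ has determinant $-3p_1^{-4}e^{2h}\neq0$, so the Model
statement holds for a small $B$. The first order perturbation becomes $e^hf$,
which does not affect the secular vectors.

The resonances are the lines $p_1={\rm const}$ with $p_1^3$ rational. We claim that
each of those meeting $B$ is secular. Fix one, with primitive vector $k$. Let
$Z(\beta)$ be the mean of $f$ over the unperturbed periodic orbit $k\cdot
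q=\beta$. It is real-analytic in $\beta$ and in the eccentricity, as long as the
latter stays in $(0,|1-1/a|)$. Since $a>1/2$, the right endpoint of this interval
is less than one. At the endpoint the ellipse touches the unit circle at an
apsis, and exactly one point of the torus projects to $J$. As the endpoint is
approached, $Z(\beta)\to-\infty$ for the value of $\beta$ at that point, by
Fatou's lemma, because $|x-J|^{-1}$ is not integrable along the limit orbit. For
any other $\beta$, the quantity $Z(\beta)$ stays bounded.

So some non-constant harmonic of $Z$ is a non-zero analytic function of the
eccentricity, and cannot vanish on an interval. This proves the claim. Corollary
\ref{single} now applies. $\Box$

\section{Appendices}
\renewcommand{\thesubsection}{\Alph{subsection}}
\renewcommand{\theequation}{\Alph{subsection}.\arabic{equation}}
The notation is that of Section 3.

\subsection{Linearized equation}
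\begin{proposition}\label{lin}
Let $1/2\Lambda\leq r\leq1/\Lambda$, $N\in\fN$ and $|N|_r\leq2\Lambda$. For any
$R=TR$, bounded on $D(r)$, there is a unique pair consisting of $\chi=T\chi$ with
$\av\chi=0$, and $\Xi_N[R]\in\fM$, such that
\[
T\{N,\chi\}+\Xi_N[R]=R.
\]
The pair is linear in $R$, and $\Xi_N[R]=R$ for $R\in\fM$. For $0<\sigma<r$,
\[
|\chi|_{r-\sigma}\leq(\Lambda/\sigma)^C|R|_r,\qquad|\Xi_N[R]|_{1/\Lambda}\leq\Lambda^C|R|_r.
\]
\end{proposition}
\pf Give $z$ weight $1$, each $p_i$ weight $3/2$, and $y$ weight $0$. Then $T$
keeps exactly the monomials of weight less than $3$. Their weights are
$0,1,\frac32,2,\frac52$. Write $N=\varpi\cdot I+N'$, where $N'$ has weight at
least $3$. Then
\[
\{N,\chi\}=D_\varpi\chi+\{N',\chi\}.
\]
The Poisson bracket lowers the total weight by at most $5/2$. So the operator
$\{N',\cdot\}$ raises the weight by at least $1/2$, and the system is triangular.
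Its component of weight $\rho$ is
\[
D_\varpi\chi^{(\rho)}+\Xi^{(\rho)}=R^{(\rho)}-\{N',\chi^{(<\rho)}\}^{(\rho)}.
\]
Thus $\Xi^{(\rho)}$ is the mean of the right-hand side, and $\chi^{(\rho)}$ is
found by a Fourier series. By (\ref{dio}) and the Cauchy inequality, each of the
five steps costs a factor $(\Lambda/\sigma)^C$, for an analyticity loss
$\sigma/5$. The estimate for the polynomial $\Xi_N[R]$ follows by taking
$\sigma=r/2$. $\Box$

\subsection{Proof of Lemma \ref{mod}}
Let $r_j=(1+2^{-j})/2\Lambda$. We construct $\Phi_j\in\fM$, $N_j\in\fN$ and
symplectic maps $G_j:D(r_j)\to D(r_0)$ such that
\[
(N+P-\Phi_j)\circ G_j=N_j+P_j,\qquad|P_j|_{r_j}\leq\mu_j.
\]
The construction starts with $\Phi_0=0$, $G_0={\tt id}$, $N_0=N$, $P_0=P$,
$\mu_0=\mu$. Assume inductively that $|N_j|_{r_j}\leq2\Lambda$ and $|G_j-{\tt
id}|_{r_j}\leq\Lambda^{-C_0}$, for a large $C_0(n)$.

By Proposition \ref{lin}, the linear operator
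$\Phi\mapsto\Xi_{N_j}[T(\Phi\circ G_j)]$ on $\fM$ differs from the identity by at
most $\Lambda^{C-C_0}\leq1/2$. Hence there is a unique $\Phi'\in\fM$ such that
\[
\Xi_{N_j}[TR]=0,\qquad\mbox{where }R=P_j-\Phi'\circ G_j,
\]
and $|\Phi'|\leq\Lambda^C\mu_j$. Let $\chi$ solve $T\{N_j,\chi\}=TR$, and put
\[
\Phi_{j+1}=\Phi_j+\Phi',\qquad G_{j+1}=G_j\circ X^1_\chi,\qquad
N_{j+1}=N_j+R-\{N_j,\chi\}.
\]
Then $N_{j+1}\in\fN$, and by Taylor's formula
\[
P_{j+1}=\int_0^1\{\chi,R+(1-t)\{\chi,N_j\}\}\circ X^t_\chi\,dt.
\]
Since $r_j-r_{j+1}=2^{-j-2}/\Lambda$, Proposition \ref{lin} and the Cauchy
inequality show the following. On $D(r_{j+1})$ the flow $X^t_\chi$ is defined for
$0\leq t\leq1$, the increments of $\Phi_j,G_j,N_j$ are bounded by
$(2^j\Lambda)^C\mu_j$, and one can take
\[
\mu_{j+1}=(2^j\Lambda)^C\mu_j^2.
\]
If $\mu$ is less than a sufficiently large negative power of $\Lambda$, then
$\mu_j\leq2^{-(C+1)j}\mu$. So the increments add up to $O(\Lambda^C\mu)$, which
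justifies the inductive assumption. The sequences converge uniformly on
$D(1/2\Lambda)$ to the required $\Phi$, $G$ and ${\sf N}$. Each step preserves
reality and holomorphic dependence on parameters, and so does the uniform limit.
$\Box$

\begin{thebibliography}{99}
\bibitem{P} H. Poincar\'e. {\em Les m\'ethodes nouvelles de la m\'ecanique
c\'eleste}, Vol. I. Gauthier-Villars, Paris, 1892.

\bibitem{AKN} V.I. Arnold, V.V. Kozlov, A.I. Neishtadt. {\em Mathematical aspects
of classical and celestial mechanics}, 3rd ed. Springer, 2006.

\bibitem{K} V.V. Kozlov. {\em Symmetries, topology and resonances in Hamiltonian
mechanics}. Springer, 1996.

\bibitem{Fer} E. Fermi. Beweis, dass ein mechanisches Normalsystem im allgemeinen
quasi-ergodisch ist. {\em Phys. Z.} 24 (1923), 261--265.

\bibitem{BFGG} G. Benettin, G. Ferrari, L. Galgani, A. Giorgilli. An extension of
the Poincar\'e--Fermi theorem on the nonexistence of invariant manifolds in
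nearly integrable Hamiltonian systems. {\em Nuovo Cimento B} 72 (1982), 137--148.

\bibitem{MY} S. Motonaga, K. Yagasaki. Obstructions to integrability of nearly
integrable dynamical systems near regular level sets. {\em Arch. Ration. Mech.
Anal.} 247 (2023).

\bibitem{GM} M. Gidea, S. Motonaga. Partial breakdown of integrability in nearly
integrable systems. arXiv:2610.30354.

\bibitem{ZMEV} N. Zafeiriadis, E. Meletlidou, C. Efthymiopoulos, C. Volos.
Nonintegrability theorem on perturbed integrable Hamiltonian dynamical systems
with two independent resonances. arXiv:2611.04962.

\bibitem{MM} L. Markus, K.R. Meyer. Generic Hamiltonian dynamical systems are
neither integrable nor ergodic. {\em Mem. Amer. Math. Soc.} 144 (1974).

\bibitem{Z} S.L. Ziglin. Branching of solutions and nonexistence of first
integrals in Hamiltonian mechanics, I. {\em Funct. Anal. Appl.} 16 (1982),
181--189.

\bibitem{Y} K. Yagasaki. Non-integrability of the restricted three-body problem.
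{\em Ergodic Theory Dynam. Systems} 44 (2024).

\bibitem{X} Z. Xia. Melnikov method and transversal homoclinic points in the
restricted three-body problem. {\em J. Differential Equations} 96 (1992),
170--184.

\bibitem{GMS} M. Guardia, P. Mart\'{\i}n, T.M. Seara. Oscillatory motions for the
restricted planar circular three body problem. {\em Invent. Math.} 203 (2016),
417--492.

\bibitem{R} M. Rudnev. Hamilton-Jacobi method for a simple resonance. arXiv
preprint, 2003.

\bibitem{PM} R. P\'erez-Marco. Convergence or generic divergence of the Birkhoff
normal form. {\em Ann. of Math.} 157 (2003), 557--574.

\bibitem{AMS} M.-C. Arnaud, J.E. Massetti, A. Sorrentino. On the fragility of
periodic tori for families of symplectic twist maps. arXiv:2202.00313.

\bibitem{Mo} J. Moser. Convergent series expansions for quasi-periodic motions.
{\em Math. Ann.} 169 (1967), 136--176.

\bibitem{Fe} J. F\'ejoz. D\'emonstration du `th\'eor\`eme d'Arnold' sur la
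stabilit\'e du syst\`eme plan\'etaire (d'apr\`es Herman). {\em Ergodic Theory
Dynam. Systems} 24 (2004), 1521--1582.

\bibitem{Ch} C.-Q. Cheng. Birkhoff--Kolmogorov--Arnold--Moser tori in convex
Hamiltonian systems. {\em Comm. Math. Phys.} 177 (1996), 529--559.

\bibitem{CG} L. Corsi, G. Gentile. Oscillator synchronisation under arbitrary
quasi-periodic forcing. {\em Comm. Math. Phys.} 316 (2012), 489--529.

\bibitem{Ru} H. R\"ussmann. \"Uber das Verhalten analytischer Hamiltonscher
Differentialgleichungen in der N\"ahe einer Gleichgewichtsl\"osung. {\em Math.
Ann.} 154 (1964), 285--300.

\bibitem{I} H. Ito. Convergence of Birkhoff normal forms for integrable systems.
{\em Comment. Math. Helv.} 64 (1989), 412--461.

\bibitem{Ko} A.N. Kolmogorov. On conservation of conditionally periodic motions
for a small change in Hamilton's function. {\em Dokl. Akad. Nauk SSSR} 98 (1954),
527--530.

\bibitem{A} V.I. Arnold. Proof of a theorem of A.N. Kolmogorov on the invariance
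of quasi-periodic motions under small perturbations of the Hamiltonian. {\em
Russian Math. Surveys} 18:5 (1963), 9--36.

\bibitem{Po1} J. P\"oschel. Integrability of Hamiltonian systems on Cantor sets.
{\em Comm. Pure Appl. Math.} 35 (1982), 653--696.

\bibitem{Po2} J. P\"oschel. A lecture on the classical KAM theorem. {\em Proc.
Sympos. Pure Math.} 69 (2001), 707--732.
\end{thebibliography}

\end{document}
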